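# Semidefinite programming in $\tilde O(\varepsilon^{-3/2})$ matrix–vector products, and a matching lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the number of matrix–vector products needed to minimize the largest eigenvalue of a convex combination of symmetric matrices. This is the standard saddle-point form of semidefinite programming. We give a randomized algorithm that finds an $\varepsilon$-optimal primal–dual pair with $\tilde O(\varepsilon^{-3/2})$ products, in time $\tilde O(N\varepsilon^{-3/2})$ on inputs of size $N$. The best previous exponent was $5/2$. We also prove that every randomized algorithm needs $\Omega(\varepsilon^{-3/2})$ products. The algorithm uses a low-rank model at all time scales at once. It needs no assumption on rank, eigengap or complementarity.

## 1. Problem and results

Let $A_1,\dots,A_m$ be real symmetric $n\times n$ matrices of operator norm at most 1, and put $A(y)=\sum_i y_iA_i$. Let $\Delta_m$ be the probability simplex and $\mathcal S_n=\{X\succeq0:\operatorname{tr}X=1\}$. We study

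$$
\mathrm{val}=\min_{y\in\Delta_m}\lambda_{\max}(A(y))=\max_{X\in\mathcal S_n}\min_i\langle A_i,X\rangle .
$$

The duality gap of a pair is $\operatorname{gap}(y,X)=\lambda_{\max}(A(y))-\min_i\langle A_i,X\rangle$.

A **query** takes $y\in\mathbb R^m$ and $u,v\in\mathbb R^n$, and returns $A(y)v$ and $(u^\top A_iv)_{i\le m}$. For explicit input it costs $O(N)$ operations, where $N=m+n+\sum_i\operatorname{nnz}(A_i)$. We ask how many queries are needed when the dependence on $m$ and $n$ is at most polylogarithmic.

### Previous results

- Mirror-prox and smoothing [18, 19] take $\tilde O(1/\varepsilon)$ iterations, but each forms a full matrix exponential.
- Arora and Kale [1] sketched the exponential. Baes, Bürgisser and Nemirovski [2] reached $\tilde O(\varepsilon^{-5/2})$ queries in 2013. Carmon, Duchi, Sidford and Tian [5] obtained the same exponent with a rank-one sketch, in time $\tilde O(N\varepsilon^{-2}+\min\{N,n^2\}\varepsilon^{-5/2})$.
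- The 2026 comparison by Brandão, Dalzell, Gilyén and Vasconcelos [3] still lists $5/2$ as the best accuracy exponent for sparse first-order solvers. Their own solver can be sublinear in $N$, at a higher cost in $1/\varepsilon$.
- Spectral bundle methods [11, 9, 15] have an $O(\varepsilon^{-3})$ iteration bound in general. They converge linearly under strict complementarity when the bundle captures the rank of the solution.
- The best lower bound we know is $\tilde\Omega(\varepsilon^{-2/3})$, which comes from diagonal matrices. It is due to Kornowski and Shamir [13] for deterministic algorithms. A preprint of Wu and Fang [23] treats randomized algorithms.

### New results

**Theorem 1.** Let $\varepsilon,\delta\in(0,1)$ and $L_0=\log(2mn/(\varepsilon\delta))$. There is a randomized algorithm that makes $O(\varepsilon^{-3/2}L_0^{10})$ queries and returns $y\in\Delta_m$ and a matrix $V$ with $O(L_0^8/\varepsilon)$ columns and $VV^\top\in\mathcal S_n$. With probability at least $1-\delta$,
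$$\operatorname{gap}(y,VV^\top)\le\varepsilon .$$
The algorithm uses $\tilde O((m+n)\varepsilon^{-3/2})$ further operations, so its running time is $\tilde O(N\varepsilon^{-3/2})$.

**Theorem 2.** For every sufficiently small $\varepsilon$ there are $n=O(\varepsilon^{-3/2})$ and $m=O(\varepsilon^{-2})$ with the following property. Suppose a randomized algorithm, on every instance of this size, returns $y\in\Delta_m$ with $\lambda_{\max}(A(y))\le\mathrm{val}+\varepsilon$ with probability at least $1/2$. Then it makes $\Omega(\varepsilon^{-3/2})$ queries in the worst case. This holds even if a query at $v$ returns all of $A_1v,\dots,A_mv$.

**Corollary.** Consider $\mathrm{OPT}=\max\{\langle C,X\rangle:\langle A_i,X\rangle\le b_i,\ X\succeq0\}$ with $\|C\|,\|A_i\|\le1$ and input size $N$. Assume strong duality, a primal solution of trace at most $r_p$, and a dual solution of $\ell_1$-norm at most $r_d$, for given $r_p,r_d\ge1$. In time $\tilde O(N(r_pr_d/\varepsilon)^{3/2})$ one can find, with high probability, a factored $X\succeq0$ with objective at least $\mathrm{OPT}-\varepsilon$ and constraint violation at most $\varepsilon/r_d$.

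*Proof.* Append a zero row and column to the data, so that $X/r_p$ ranges over $\mathcal S_{n+1}$. Drop the vacuous constraints with $b_i>r_p$. The matrices $C$ and $C-2r_d(A_i-(b_i/r_p)\mathrm{Id})$ have norm at most $5r_d$. Rescale them and apply Theorem 1 with accuracy $\varepsilon/(5r_pr_d)$. If $v\ge0$ is the largest violation of the resulting $X$, then $\langle C,X\rangle-2r_dv\ge\mathrm{OPT}-\varepsilon$. Duality gives $\langle C,X\rangle\le\mathrm{OPT}+r_dv$. Both claims follow. ∎

**Scope.** We use exact real arithmetic, with elementary functions and Gaussian samples at unit cost. The time bound uses matrix multiplication with exponent below $5/2$. Classical multiplication adds $\tilde O(n\varepsilon^{-2})$ operations and no queries. Theorem 2 concerns finding $y$, and does not cover estimating $\mathrm{val}$ alone. We have not optimized the logarithms.

### Ideas and credit

Our algorithm shares some features with the spectral bundle method of Helmberg and Rendl [11], as developed by Ding and Grimmer [9] and Liao, Ding and Zheng [15]. That method replaces a constraint by an exact penalty. It treats a small leading subspace exactly and the remainder coarsely. A proximal term keeps the iterates near a centre where this model is accurate.

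We keep one low-rank model for each dyadic $k$. It has rank $O(k)$, is rebuilt every $k$ steps, and describes only the difference between two successive centres in the hierarchy. Each scale therefore costs $O(1)$ exponential–vector products per step. There are $\tilde O(1/\varepsilon)$ steps, and each such product costs $\tilde O(\varepsilon^{-1/2})$ queries.

The estimator adapts Hutch++ [16] and dynamic trace estimation [8, 22]. Regularizing towards centres at several dyadic scales is the idea of the prox multi-point method of Karmarkar, O'Carroll and Sidford [12] for matrix games. Variance reduction was used for diagonally constrained SDPs in [14]. The lower bound builds on the Wishart conditioning argument of Braverman, Hazan, Simchowitz and Woodworth [4].

## 2. Preliminaries

For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ are the operator, Frobenius and nuclear norms. Constants in $O(\cdot)$ are absolute. Let $L$ be the least even integer above $C_0L_0$, where $C_0$ is a sufficiently large constant. Put
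$$
\eta=L^{-4},\qquad \tau=3L^2,\qquad T=2^J\in[L^7/\varepsilon,\,2L^7/\varepsilon).
$$
Then $J+1\le L$ and $\log(2mn)\le L$. In Sections 3–5, "with high probability" means with failure probability at most $(2mnT)^{O(1)}e^{-L}$. For large $C_0$, all these failure probabilities sum to at most $\delta$.

**Divergences.** Let $D(U\|X)=\operatorname{tr}(U\log U-U\log X-U+X)$ for $U\succeq0$ and $X\succ0$. For probability vectors, $D$ is the Kullback–Leibler divergence. We have
$$
D(u\|q)\ge\tfrac12\|u-q\|_1^2,\qquad D(U\|X)\ge\|U^{1/2}-X^{1/2}\|_F^2. \tag{1}
$$
The first is Pinsker's inequality. For the second, expand both sides in the eigenbases of $U$ and $X$ and use $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. The function $\operatorname{tr}e^H$ is convex. Hence $D(U\|e^H)$ is convex in $H$. Likewise $D(u\|\operatorname{softmax}\theta)$ is convex in $\theta$.

**Quadratic forms.** Let $G$ be an $n\times k$ standard Gaussian matrix and $M$ a fixed square matrix. Then $k^{-1}\operatorname{tr}(G^\top MG)$ has mean $\operatorname{tr}M$ and variance at most $2\|M\|_F^2/k$. With probability at least $1-2e^{-L}$,
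$$
|k^{-1}\operatorname{tr}(G^\top MG)-\operatorname{tr}M|\le2\|M\|_F\big(\sqrt{L/k}+L/k\big)\le 4L\|M\|_F/\sqrt k. \tag{2}
$$
This is the usual Chernoff bound: diagonalize the symmetric part of $M$ and use $\log\mathbb Ee^{\lambda(z^2-1)}\le\lambda^2/(1-2|\lambda|)$ for standard normal $z$.

**Martingales.** Let $x_i$ be martingale differences with conditional variances $v_i$. With probability at least $1-e^{-L}$, simultaneously for all $r$,
$$
\sum_{i\le r}x_i\le L+\tfrac12\sum_{i\le r}(x_i^2+v_i). \tag{3}
$$
Indeed, $e^{x-x^2/2}\le1+x+x^2/2$ for all real $x$. So $\exp\sum_i(x_i-x_i^2/2-v_i/2)$ is a supermartingale, and Ville's inequality applies.

**Lemma 3.** Let $x_1,\dots,x_r\in\mathbb R^d$ be independent centred Gaussian vectors with covariances $K_i$, where $\operatorname{tr}K_i\le s$. With probability at least $1-de^{-L}$, every unit vector $v$ orthogonal to all the $x_i$ satisfies $v^\top(\sum_iK_i)v\le6sL$.

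*Proof.* Assume $s>0$ and let $\theta=1/(3s)$. We have
$$\mathbb E(x_ix_i^\top)^2=(\operatorname{tr}K_i)K_i+2K_i^2\preceq3sK_i.$$
Since $e^{-Y}\preceq\mathrm{Id}-Y+Y^2/2$ for $Y\succeq0$, it follows that $\log\mathbb Ee^{-\theta x_ix_i^\top}\preceq-\theta K_i/2$. Independent symmetric random matrices satisfy $\mathbb E\operatorname{tr}\exp\sum_iY_i\le\operatorname{tr}\exp\sum_i\log\mathbb Ee^{Y_i}$ [21, Lemma 3.4]. Therefore
$$\mathbb E\operatorname{tr}\exp\Big(\theta\sum_i(K_i/2-x_ix_i^\top)\Big)\le d.$$
By Markov's inequality, $\sum_i(K_i/2-x_ix_i^\top)\preceq3sL\,\mathrm{Id}$ with the stated probability. ∎

**Lemma 4.** Let $O$ be a Haar-distributed $k\times k$ orthogonal matrix. Then $\mathbb Ee^{\operatorname{tr}(MO)}\le\exp(3\|M\|_F^2/(2k))$. In particular, $|\operatorname{tr}(MO)|\le\|M\|_F\sqrt{6L/k}$ with probability at least $1-2e^{-L}$.

*Proof.* Write a square standard Gaussian matrix as $G=O(G^\top G)^{1/2}$. The two factors are independent, and $\mathbb E[G\mid O]=\alpha O$, where $\alpha$ is the mean singular value of $G$. A uniformly chosen singular value has second moment $k$ and fourth moment $k(2k+1)\le3k^2$. Hölder's inequality gives $\alpha^2\ge k/3$. By Jensen's inequality,
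$$\mathbb Ee^{\operatorname{tr}(MO)}\le\mathbb Ee^{\operatorname{tr}(MG)/\alpha}=e^{\|M\|_F^2/(2\alpha^2)}.$$
The tail bound follows by Chernoff's method. ∎

## 3. The penalty and the low-rank model

We replace the trace constraint by an exact penalty, so that no matrix exponential has to be normalized. For indices $a=(i,\pm)$ put $B_a=A_i\mp\mathrm{Id}$ and $c_a=\pm1$. Then $\|B_a\|\le2$. Define
$$
B(p)=\sum_ap_aB_a,\qquad \mathcal B(X)=(\langle B_a,X\rangle)_a,\qquad \ell(X)=c+\mathcal B(X).
$$
For $p\in\Delta_{2m}$ and $X\succeq0$ let
$$
\Gamma(p,X)=\max_{U\in\mathcal S_n}\langle p,\ell(U)\rangle-\min_a\ell_a(X).
$$
Put $y_i=p_{i,+}+p_{i,-}$ and $X^\circ=X/\operatorname{tr}X$. If $X=0$, let $X^\circ$ be any rank-one element of $\mathcal S_n$. Then
$$
0\le\operatorname{gap}(y,X^\circ)\le\Gamma(p,X). \tag{4}
$$
To see this, note that $\langle p,\ell(U)\rangle=\langle A(y),U\rangle$ on $\mathcal S_n$. Also $\min_a\ell_a(X)=\min_i\langle A_i,X\rangle-|1-\operatorname{tr}X|$, while $\|X-X^\circ\|_1=|1-\operatorname{tr}X|$.

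**Procedure $\mathrm{Est}(R,R',k)$.** The inputs are symmetric matrices that we can apply to vectors. Let $M=R^2-R'^2$.

1. Draw an $n\times k$ standard Gaussian matrix $G_0$. Choose $Q$ with $\min(n,2k)$ orthonormal columns whose range contains the columns of $R'G_0$ and $(R-R')G_0$. If $2k\ge n$, take $Q=\mathrm{Id}$. Let $P=QQ^\top$.
2. Draw a fresh $n\times k$ standard Gaussian matrix $G$. Return the vector
$$d_a=\operatorname{tr}(Q^\top B_aMQ)+k^{-1}\operatorname{tr}\big(G^\top B_aM(\mathrm{Id}-P)G\big).$$

This takes $O(k)$ applications of $R$ and $R'$, and $O(k)$ further queries.

**Lemma 5.** Let $\xi=d-\mathcal B(M)$ and $\sigma=\|M(\mathrm{Id}-P)\|_F/\sqrt k$. Given $P$, each $\xi_a$ has mean zero and variance at most $8\sigma^2$. With high probability,
$$
\|\xi\|_\infty\le8L\sigma,\qquad k\sigma\le\sqrt{6L}\,(\|R\|_F+\|R'\|_F)\,\|R-R'\|_F. \tag{5}
$$

*Proof.* All claims but the last follow from the quadratic-form bounds applied to $B_aM(\mathrm{Id}-P)$. For $F\in\{R',R-R'\}$, Lemma 3 applied to the columns of $FG_0$ gives $\|F(\mathrm{Id}-P)\|\le\|F\|_F\sqrt{6L/k}$. Now use $M=R(R-R')+(R-R')R'$. ∎

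## 4. The main iteration

A *dyadic interval* is a set $I=\{(r-1)2^j+1,\dots,r2^j\}\subseteq[T]$, and $j$ is its level. Write $I^+$ for its parent and $I^-$ for the preceding interval of the same length. The number $\Lambda=\sum_{I\ni t}|I|^{-1}\in[1,2)$ does not depend on $t$.

Let $q_0\in\Delta_{2m}$ be uniform and $X_0=\mathrm{Id}/n$. Each dyadic interval has a *centre* $(q_I,X_I)$. If $1\in I$, the centre is $(q_0,X_0)$. Otherwise
$$
\log X_I=\frac1{|I|}\sum_{t\in I^-}\log X_t,\qquad q_I=\operatorname{softmax}\Big(\frac1{|I|}\sum_{t\in I^-}\log q_t\Big).
$$
In particular, the centre of $\{t\}$ is $(q_{t-1},X_{t-1})$. Define
$$
\operatorname{Prox}_t(g)=\operatorname{softmax}\Big(\Lambda^{-1}\Big[\sum_{I\ni t}|I|^{-1}\log q_I-\eta g\Big]\Big).
$$

Let $\varphi$ be a polynomial with $|\varphi(x)-e^{x/2}|\le1/(T\sqrt n)$ on $[-\log n-2\eta T,\ \log(2\tau)]$. On $[0,b]$, the function $e^{-x}$ has a uniform $\gamma$-approximation of degree $O(\sqrt{\max\{b,\log(1/\gamma)\}\log(1/\gamma)})$ [20]. So we may take
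$$\deg\varphi=O(L^2/\sqrt\varepsilon),$$
and Chebyshev interpolation constructs such a polynomial. Put $R_t=\varphi(\log X_t)$ and $R_I=\varphi(\log X_I)$. For the root $I=[T]$, put $R_{I^+}=0$.

**Algorithm.** For $t=1,\dots,T$:

1. For each dyadic $I$ with $\min I=t$, compute $d_I=\mathrm{Est}(R_I,R_{I^+},|I|)$.
2. Set $g'_t=c+\sum_{I\ni t}d_I$ and $p_t=\operatorname{Prox}_t(g_t')$.
3. Set $\log X_t=\Lambda^{-1}\big[\sum_{I\ni t}|I|^{-1}\log X_I+\eta B(p_t)\big]$.
4. Compute $d_t^*=\mathrm{Est}(R_t,R_{\{t\}},1)$. Set $g_t=g_t'+d_t^*$ and $q_t=\operatorname{Prox}_t(g_t)$.

By induction, each matrix $\log X_t$ or $\log X_I$ has the form $-(\log n)\mathrm{Id}+B(w)$ with $\|w\|_1\le\eta T$. We store only $w$. One application of $R_t$ or $R_I$ then costs $\deg\varphi$ queries. For each such $X$ and its polynomial approximation $R$,
$$
\operatorname{tr}X\le2\tau\ \Longrightarrow\ \|R-X^{1/2}\|_F\le\frac1T,\quad\|R\|_F=O(L),\quad\|R^2-X\|_1=O(L/T). \tag{6}
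$$

Index the calls to Est by $e$, in the order they are made. There are fewer than $3T$ calls. Each has an interval $I_e$, namely $I$ in step 1 and $\{t\}$ in step 4. Its sample size is $k_e=|I_e|$. Let $h_e=\|R-R'\|_F$ for its two arguments, and let $\xi_e,\sigma_e$ be as in Lemma 5. The estimated differences telescope, so
$$
g_t=c+\mathcal B(R_t^2)+\sum_{e:\,t\in I_e}\xi_e. \tag{7}
$$

**Proposition 6.** Let $\bar p$ and $\bar X$ be the averages of $p_t$ and $X_t$ over $[T]$. With high probability, all iterates and centres have trace at most $\tau$, and
$$
\Gamma(\bar p,\bar X)\le2\varepsilon/L,\qquad\sum_eh_e^2=O(L^3).
$$

*Proof.* Put $\zeta_e=\eta k_e\xi_e$ and $\rho_e=8L\eta k_e\sigma_e$. With high probability (5) holds for every call, so $\|\zeta_e\|_\infty\le\rho_e$.

The centre $q_{I_e}$ is determined before call $e$. Fix a vertex $u$ of $\Delta_{2m}$. Given the past and the projector of call $e$, the variable $\langle\zeta_e,u-q_{I_e}\rangle$ has mean zero and variance at most $32(\eta k_e\sigma_e)^2\le\rho_e^2$. Apply (3) to each vertex and take convex combinations. With high probability, for every initial segment of the calls and every $u\in\Delta_{2m}$,
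$$
\sum_e\langle\zeta_e,u-q_{I_e}\rangle\le L+3\sum_e\rho_e^2. \tag{8}
$$
The rest of the proof is deterministic on these events.

For $u\in\Delta_{2m}$ and $U\in\mathcal S_n$ define
$$
\Gamma_t=\langle p_t,\ell(U)\rangle-\langle u,\ell(X_t)\rangle,\qquad
S_s=\sum_{t\le s}\sum_{I\ni t}\frac{D(X_t\|X_I)+D(p_t\|q_I)}{|I|}.
$$
We prove by induction on $s$ that $\operatorname{tr}X_s\le\tau$ and that, for all $u$ and $U$,
$$
\eta\sum_{t\le s}\Gamma_t+D(U\|X_s)+\tfrac14S_s\le2L^2. \tag{9}
$$
Assume $\operatorname{tr}X_t\le\tau$ for $t<s$. By convexity of $\operatorname{tr}\exp$, every centre used up to round $s$ has trace at most $\tau$. Also $\operatorname{tr}X_s\le e^{2\eta}\tau\le2\tau$. So (6) applies to every matrix used so far. Below, $\sum_e$ runs over the calls in rounds $1,\dots,s$.

**Step 1: the proximal inequality.** The three-point identity for Bregman divergences, applied to the three updates, gives
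$$
\begin{aligned}
\eta\langle B(p_t),U-X_t\rangle&=\sum_{I\ni t}|I|^{-1}[D(U\|X_I)-D(U\|X_t)-D(X_t\|X_I)],\\
\eta\langle g_t,q_t-u\rangle&=\sum_{I\ni t}|I|^{-1}[D(u\|q_I)-D(u\|q_t)-D(q_t\|q_I)],\\
\eta\langle g_t',p_t-q_t\rangle&=\sum_{I\ni t}|I|^{-1}[D(q_t\|q_I)-D(q_t\|p_t)-D(p_t\|q_I)].
\end{aligned}
$$
By (1),
$$\eta\langle d_t^*,p_t-q_t\rangle\le\tfrac12\eta^2\|d_t^*\|_\infty^2+\Lambda D(q_t\|p_t).$$
The four left-hand sides add up to $\eta\Gamma_t-\eta\langle\ell(X_t)-g_t,p_t-u\rangle$.

If $1\notin I$, convexity shows that $D(U\|X_I)+D(u\|q_I)$ is at most the average of $D(U\|X_t)+D(u\|q_t)$ over $I^-$. So, summed over $t\le s$, the terms involving $u$ and $U$ telescope on each level to at most
$$D(U\|X_0)+D(u\|q_0)\le\log(2mn)\le L.$$
On level 0 we also keep the final term $-D(U\|X_s)$. There are at most $L$ levels, so
$$
\eta\sum_{t\le s}\Gamma_t+D(U\|X_s)+S_s\le L^2+\frac{\eta^2}2\sum_{t\le s}\|d_t^*\|_\infty^2+\eta\sum_{t\le s}\langle\ell(X_t)-g_t,p_t-u\rangle. \tag{10}
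$$

**Step 2: the estimation error.** By (6) and (7), the last term of (10) is at most
$$
1+\sum_e\frac1{k_e}\sum_{t\in I_e,\ t\le s}\big[\langle\zeta_e,u-q_{I_e}\rangle+\langle\zeta_e,q_{I_e}-p_t\rangle\big].
$$
The sum of the first inner products differs from the left side of (8) only for calls with $I_e\not\subseteq[s]$. There are at most $L$ such calls, and each changes the sum by at most $2\rho_e\le1+\rho_e^2$. So this part is at most $2L+4\sum_e\rho_e^2$.

By (1), each second inner product is at most $2\rho_e^2+\frac14D(p_t\|q_{I_e})$. Each interval belongs to at most two calls, so this part is at most $2\sum_e\rho_e^2+S_s/2$.

By (5) and (6), $\rho_e=O(\eta L^{5/2})h_e=O(L^{-3/2})h_e$. For a call in step 4 of the algorithm, we also have
$$\eta\|d_t^*\|_\infty\le\rho_e+O(\eta L)h_e=O(L^{-3/2})h_e.$$
Hence the right side of (10) is at most
$$
L^2+2L+1+\tfrac12S_s+O(L^{-3})\sum_eh_e^2. \tag{11}
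$$

**Step 3: the distances between centres.** Consider the call that computes $d_I$, where $I\subseteq[s]$ is not the root. Use the triangle inequality through $X_t^{1/2}$, apply (1) and (6), and average over $t\in I$. This gives
$$
h_e^2\le\frac3{|I|}\sum_{t\in I}[D(X_t\|X_I)+D(X_t\|X_{I^+})]+\frac{12}{T^2}.
$$
The call that computes $d_t^*$ has $h_e^2\le2D(X_t\|X_{\{t\}})+8/T^2$. Since $|I^+|=2|I|$, these calls contribute $O(S_s+1)$ in total. Every other call has $s\in I_e$. There are at most $L$ of them, and each has $h_e^2=O(L^2)$. Thus
$$
\sum_eh_e^2=O(S_s+L^3). \tag{12}
$$

Since $L$ is large, (10)–(12) imply (9).

Now choose $u,U$ to maximize $\sum_{t\le s}\Gamma_t$. The maximum is $s$ times the value of $\Gamma$ at the averages of the first $s$ iterates, which is nonnegative by (4). Hence $D(U\|X_s)\le2L^2$ and $S_s\le8L^2$. By (1),
$$\operatorname{tr}X_s\le(1+\sqrt2L)^2\le\tau.$$
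This completes the induction. At $s=T$, (9) gives $\Gamma(\bar p,\bar X)\le2L^2/(\eta T)\le2\varepsilon/L$, and (12) gives $\sum_eh_e^2=O(L^3)$. ∎

## 5. An explicit low-rank primal solution

So far $\bar X$ is known only implicitly. We now compress it using fresh randomness. Fix a run for which Proposition 6 holds.

For a dyadic interval $I$ let $r_I=\max_{t\in I}\|R_t-R_{\min I}\|_F$. Each $R_t$ with $t\in I$ is joined to $R_I$ by a chain of at most $L$ calls whose intervals lie in $I$. Hence $r_I^2\le4L\sum_{e:I_e\subseteq I}h_e^2$. Summing over $I$ gives
$$
\sum_Ir_I^2=O(L^5). \tag{13}
$$

We construct matrices $C_I\in\mathbb R^{n\times L|I|}$ from the top of the dyadic tree downwards. All vectors $z_t,z_t'$ below are fresh standard Gaussian vectors.

**Start.** If $n\le LT$, start at the lowest level with $L|I|\ge n$, and set $C_I=[\mathrm{Id},0]$ on that level. Otherwise start at the root with $k=LT/2$. Choose $Q$ with $k$ orthonormal columns whose range contains $R_tz_t$ for all $t\in[T]$. With $P=QQ^\top$ and a fresh $n\times k$ standard Gaussian matrix $G$, set
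$$C_{[T]}=[\,Q,\ (\mathrm{Id}-P)G/\sqrt k\,].$$

**Split.** Suppose $C=C_I$ is given and $|I|\ge2$. Put $k=L|I|/2$ and $E_t=R_t-R_{\min I}$. Choose a $2k\times2k$ orthogonal matrix $[Q_1,Q_2]$, with $k$ columns in each block, such that the range of $Q_1$ contains the $2|I|\le k$ vectors
$$C^\top R_tz_t,\qquad C^\top E_tz_t'\qquad(t\in I).$$
Let $C_1=CQ_1$ and $C_2=CQ_2$, and draw a Haar orthogonal $k\times k$ matrix $O$. Assign $C_1+C_2O$ to the left child of $I$ and $C_1-C_2O$ to the right child.

**Output.** Let $V_0=T^{-1/2}[R_1C_{\{1\}},\dots,R_TC_{\{T\}}]$. It has $LT$ columns.

**Proposition 7.** With high probability, $\|\mathcal B(V_0V_0^\top-\bar X)\|_\infty=O(L^4/T)$.

*Proof.* We first show that, with high probability,
$$
\|FC_I\|_F=O(\|F\|_F)\quad\text{for all constructed }C_I\text{ and all }F\in\{R_t,\ R_t-R_{t'}\}. \tag{14}
$$
At the start this is either trivial or follows from the first bound in (2), since $k\ge L$. At a split,
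$$
\|F(C_1\pm C_2O)\|_F^2=\|FC\|_F^2\pm2\operatorname{tr}(C_1^\top F^\top FC_2O).
$$
By Lemma 4 this is at most $(1+\sqrt{12/|I|})\|FC\|_F^2$. The product of these factors over $|I|=2,4,8,\dots$ is bounded, which proves (14).

Fix $B=B_a$. Let $I_j(t)$ be the interval of level $j$ containing $t$, and define
$$
\Phi_j=\sum_{t\le T}\big\langle R_tBR_t,\ C_{I_j(t)}C_{I_j(t)}^\top-\mathrm{Id}\big\rangle.
$$
By (6), $\langle B,V_0V_0^\top-\bar X\rangle=\Phi_0/T+O(L/T)$. So it suffices to show $|\Phi_0|=O(L^4)$. We use the following inequality, obtained by stacking the $F_t$ and the $H_t$ into block columns:
$$
\Big\|\sum_tF_t^\top BH_t\Big\|_F\le\|B\|\Big(\sum_t\|F_t\|_F^2\Big)^{1/2}\Big\|\sum_tH_t^\top H_t\Big\|^{1/2}. \tag{15}
$$

*The starting level.* If $n\le LT$, then $\Phi_j=0$ on the starting level. Otherwise Lemma 3 gives $\|(\mathrm{Id}-P)\sum_tR_t^2(\mathrm{Id}-P)\|=O(L^3)$. By (15), the matrix $(\mathrm{Id}-P)\sum_tR_tBR_t(\mathrm{Id}-P)$ has Frobenius norm $O(L^{5/2}\sqrt T)$. Then (2) gives $|\Phi_J|=O(L^3)$.

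*The splits.* Let $s_t=1$ on the left half of $I$ and $s_t=-1$ on the right half. Splitting $I$ changes $\Phi$ by $x_I=2\operatorname{tr}(M_IO)$, where
$$
M_I=C_1^\top\Big(\sum_{t\in I}s_tR_tBR_t\Big)C_2=\sum_{t\in I}s_t\,C_1^\top\big(E_tBR_t+R_{\min I}BE_t\big)C_2.
$$
The second equality uses $\sum_ts_t=0$. The sampled vectors are orthogonal to the range of $Q_2$. So Lemma 3 and (14) give
$$
\Big\|\sum_{t\in I}C_2^\top R_t^2C_2\Big\|=O(L^3),\qquad\Big\|\sum_{t\in I}C_2^\top E_t^2C_2\Big\|=O(Lr_I^2).
$$
By (14) and (15), $\|M_I\|_F^2=O(L^3|I|r_I^2)$. Put $v_I=12\|M_I\|_F^2/k$. Then $v_I=O(L^2r_I^2)$, so (13) gives $\sum_Iv_I=O(L^7)$ with high probability.

The matrix $M_I$ is determined before $O$ is drawn. By Lemma 4, $\exp\sum_I(\lambda x_I-\lambda^2v_I/2)$ is a supermartingale for each fixed $\lambda$. Taking $\lambda=\pm L^{-3}$ gives, with high probability,
$$\Big|\sum_Ix_I\Big|\le L^4+L^{-3}\sum_Iv_I=O(L^4).$$
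A union bound over $a$ finishes the proof. ∎

**Proof of Theorem 1.** Propositions 6 and 7 give
$$\Gamma(\bar p,V_0V_0^\top)\le2\varepsilon/L+O(L^4/T)\le\varepsilon.$$
Return $y_i=\bar p_{i,+}+\bar p_{i,-}$ and $V=V_0/\|V_0\|_F$, or any unit vector $V$ if $V_0=0$. By (4), the gap is at most $\varepsilon$.

Each call or split on an interval $I$ uses $O(|I|)$ applications of the matrices $R$ and $O(|I|)$ further queries. The start and the output use $O(LT)$ applications. Hence the total number of queries is
$$O(LT\deg\varphi)=O(L^{10}\varepsilon^{-3/2}).$$

Each query is accompanied by $O(m+n)$ operations. Maintaining the vectors $w$, $p$ and $q$ costs $O(mL)$ per round. The remaining work consists of matrix products and QR factorizations, including the generation of Haar matrices. On an interval $I$, the nontrivial ones involve $K=O(\min\{L|I|,\,n+L\})$ columns. With fast matrix multiplication they cost $O((n+K)K^{3/2})$ [7]. The sum over all intervals is $\tilde O(nT^{3/2})$. ∎

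## 6. The lower bound

Notation is reset in this section. We construct an instance in which a good $y$ must approximate a $k\times k$ block of the inverse of a random $k^{3/2}\times k^{3/2}$ matrix, with $k\asymp1/\varepsilon$.

Let $k$ be a large power of 4 and $d=k^{3/2}$. Terms $o(1)$ refer to $k\to\infty$. Let $\mathcal W_j$ be the law of $GG^\top$ for a $j\times(j+k+1)$ standard Gaussian matrix $G$. We use the following standard facts.

- **(W1)** The law $\mathcal W_j$ is rotation invariant. If $W\sim\mathcal W_j$, the Schur complement of $W_{11}$ has law $\mathcal W_{j-1}$ and is independent of the first column. If $U$ has $i$ orthonormal rows, then $(UW^{-1}U^\top)^{-1}\sim\mathcal W_i$ [17, Theorems 3.2.10–11]. In particular, $v^\top W^{-1}v\sim1/\chi^2_{k+2}$ for a unit vector $v$, and $\mathbb EW^{-1}=\mathrm{Id}/k$.
- **(W2)** For $\nu\ge j$, the singular values of a $j\times\nu$ standard Gaussian matrix lie within $\sqrt j+t$ of $\sqrt\nu$ with probability at least $1-2e^{-t^2/2}$ [6].
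- **(W3)** If $W\sim\mathcal W_k$ and $t\ge1$, then $\Pr\big(\|W^{-1}\|^{1/2}\ge et\sqrt{2k+1}/(k+2)\big)\le t^{-(k+2)}$ [10, Proposition 10.4]. Integration gives $\mathbb E\|W^{-1}\|\le15/k$.

Let $W\sim\mathcal W_d$, let $F$ consist of the first $k$ columns of $\mathrm{Id}_d$, and put
$$S=F^\top W^{-1}F.$$
By (W1), $S^{-1}\sim\mathcal W_k$ and $\mathbb E|\operatorname{tr}S-1|\le\mathbb E|k/\chi_{k+2}^2-1|=o(1)$.

**Lemma 8.** There is an absolute constant $\theta\in(0,1)$ with the following property. If an algorithm makes at most $d/1200$ adaptive products with $W$ and outputs a matrix $Y$, then
$$\Pr(\|Y-S\|_1\le4\theta)\le1/5+o(1).$$

*Proof.* We may assume that the algorithm is deterministic and makes exactly $q=\lfloor d/1200\rfloor$ products, with orthonormal vectors.

**Step 1: the conditional law of $S$.** We claim that after $j$ products,
$$
W=N_j+Q_jW_jQ_j^\top,\qquad S=K_j+H_jW_j^{-1}H_j^\top.
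$$
Here $N_j,Q_j,H_j$ and $K_j\succeq0$ are determined by the transcript. The columns of $Q_j$ form an orthonormal basis of the complement of the queried vectors. The matrix $W_j\sim\mathcal W_{d-j}$ is independent of the transcript.

For $j=0$, take $N_0=0$, $Q_0=\mathrm{Id}$, $K_0=0$ and $H_0=F^\top$. For the inductive step, rotate the basis so that the next query is $Q_je_1$. Its answer reveals exactly the first column $\binom ab$ of $W_j$. Let $W_{j+1}$ be the Schur complement of $a$. Then
$$
W_j=\frac1a\binom ab\binom ab^{\!\top}+\begin{pmatrix}0&0\\0&W_{j+1}\end{pmatrix},\qquad
W_j^{-1}=\frac{e_1e_1^\top}a+\binom{-b^\top/a}{\mathrm{Id}}W_{j+1}^{-1}\binom{-b^\top/a}{\mathrm{Id}}^{\!\top}.
$$
Together with (W1), this proves the claim, with $K_{j+1}=K_j+H_je_1e_1^\top H_j^\top/a$.

Put $\Sigma_j=H_jH_j^\top$. The conditional mean of $S$ is $K_j+\Sigma_j/k$, so (W3) gives $\mathbb E\|\Sigma_j\|\le15$. Also $a\sim\chi^2_{d-j+k+1}$ is independent of $H_j$, and $\mathbb E[1/a]\le2/d$. Writing $K=K_q$ and $\Sigma=\Sigma_q$, we obtain
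$$\mathbb E\operatorname{tr}K\le30q/d\le1/40.$$

Write $H_q=\Sigma^{1/2}U$, where $U$ has orthonormal rows. By (W1), given the transcript,
$$
S\ \text{ has the law of }\ K+\Sigma^{1/2}S'\Sigma^{1/2},\qquad\text{where }(S')^{-1}\sim\mathcal W_k. \tag{16}
$$

**Step 2: $\Sigma$ is usually large.** By Markov's inequality, $\|\Sigma\|\le150$ and $\operatorname{tr}K\le1/4$ both hold with probability at least $4/5$. The quantity $\operatorname{tr}K+\operatorname{tr}\Sigma/k$ is the conditional mean of $\operatorname{tr}S$, so it tends to 1 in probability. Thus, with probability at least $4/5-o(1)$,
$$\|\Sigma\|\le150,\qquad\operatorname{tr}\Sigma\ge k/2.$$
Call such a transcript *good*. For a good transcript, at least $k'=\lceil k/600\rceil$ eigenvalues of $\Sigma$ are at least $1/4$.

**Step 3: two conditional copies of $S$ are far apart.** Fix a good transcript and draw independent copies $S_1,S_2$ from (16). Compress to the $k'$ leading eigenvectors of $\Sigma$. By (W1),
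$$
\|S_1-S_2\|_1\ge\tfrac14\|\Xi_1-\Xi_2\|_1,
$$
where $\Xi_1^{-1}$ and $\Xi_2^{-1}$ are independent with law $\mathcal W_{k'}$.

By the Marchenko–Pastur theorem, the spectral distribution of $k\Xi_1$ converges in probability to a fixed nondegenerate law of mean 1. So there is an absolute $\beta\in(0,1)$ such that, with probability $1-o(1)$, at least $\beta k$ eigenvalues of $k\Xi_1$ exceed $1+2\beta$.

For each corresponding eigenvector $v$, we have $kv^\top\Xi_2v\sim k/\chi^2_{k+2}$. This is at most $1+\beta$ except with probability $e^{-\Omega(k)}$. Summing $v^\top(\Xi_1-\Xi_2)v$ over these orthonormal vectors gives $\|\Xi_1-\Xi_2\|_1\ge\beta^2$ with probability $1-o(1)$.

Set $\theta=\beta^2/40$, and let $\pi$ be the conditional probability that $\|Y-S\|_1\le4\theta$. Since the transcript determines $Y$,
$$\pi^2\le\Pr(\|S_1-S_2\|_1\le8\theta)=o(1),$$
uniformly over good transcripts. The lemma follows. ∎

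**Proof of Theorem 2.** Take $\theta$ from Lemma 8, and let $k$ be the largest power of 4 with $\varepsilon\le\theta/(360k)$. By (W2) and the concentration of $\operatorname{tr}S$, with probability $1-o(1)$,
$$
\frac{\mathrm{Id}}{9k}\preceq\frac Wd\preceq5\,\mathrm{Id},\qquad\|S\|\le\frac6k,\qquad|\operatorname{tr}S-1|\le\frac\theta2. \tag{17}
$$
For the first inequality, use $\sqrt{d+k+1}-\sqrt d\sim k^{1/4}/2$ and take $t=k^{1/4}/7$. For the bound on $\|S\|$, use $(\sqrt2-1)^{-2}<6$.

*The instance.* Consider all $k\times k$ tensor products of
$$
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
Each is an orthogonal matrix, and each is symmetric or antisymmetric. Together they form an orthogonal basis of $\mathbb R^{k\times k}$. So the symmetric ones other than $\mathrm{Id}$ form an orthogonal basis $\mathcal Z$ of the traceless symmetric matrices. For $Z\in\mathcal Z$ define
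$$
M(Y)=\begin{pmatrix}W/d&F/\sqrt d\\F^\top/\sqrt d&Y\end{pmatrix},\qquad
A_{Z,\pm}=-\frac1{20}M\Big(\frac{1+3\theta}k\mathrm{Id}\pm12Z\Big).
$$
This instance has $n=d+k$ and $m\le2k^2$. On the event (17), all its matrices have norm at most 1. For any vector $v$, all the products $A_{Z,\pm}v$ can be computed from one product with $W$.

For $y\in\Delta_m$ we have $A(y)=-M(Y(y))/20$, where $Y(y)$ is a known function of $y$ and has trace $1+3\theta$. Conversely, let $Y$ be symmetric with trace $1+3\theta$, and suppose its traceless part $\sum_Zc_ZZ$ has norm at most $12/k$. Then $\|c\|_2\le12/k$, so $\|c\|_1\le12$. Hence $Y=Y(y)$ for some $y\in\Delta_m$.

*The optimal value.* Assume (17). Let $Y^*=(1+\theta)S+\alpha\,\mathrm{Id}$, with $\alpha$ chosen so that $\operatorname{tr}Y^*=1+3\theta$. Then $\alpha\ge\theta/k$, and the traceless part of $Y^*$ has norm at most $12/k$. So $Y^*=Y(y^*)$ for some $y^*\in\Delta_m$. Write
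$$
M(Y^*)=\begin{pmatrix}\frac{W}{(1+\theta)d}&F/\sqrt d\\F^\top/\sqrt d&(1+\theta)S\end{pmatrix}+\begin{pmatrix}\frac{\theta W}{(1+\theta)d}&0\\0&\alpha\,\mathrm{Id}\end{pmatrix}.
$$
The first matrix has Schur complement zero, so it is positive semidefinite. The second is at least $\frac{\theta}{18k}\mathrm{Id}$. Therefore
$$\mathrm{val}\le-\theta/(360k)\le-\varepsilon.$$

*The reduction.* On (17), any $\varepsilon$-optimal $y$ satisfies $A(y)\preceq0$, that is, $M(Y(y))\succeq0$. Taking the Schur complement gives $Y(y)\succeq S$. Hence
$$
\|Y(y)-S\|_1=1+3\theta-\operatorname{tr}S\le4\theta.
$$
An algorithm as in the theorem therefore achieves this bound with probability at least $1/2-o(1)$. By Lemma 8, it must make more than $d/1200=\Omega(\varepsilon^{-3/2})$ queries. ∎
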